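# Sharp bounds on Kronecker coefficients with few rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pak and Panova bounded the Kronecker coefficients of partitions of $n$ with at most $\ell\le m\le r$ rows. We improve their bound and determine the largest such coefficient up to a factor $e^{O(\min(r^2,n))}$, uniformly in all four parameters. We also estimate individual coefficients. Let $L(\lambda)$ be the length of the longest row or column of $\lambda$. Whenever $L(\lambda)L(\mu)L(\nu)\le cn^2$, we prove that $g(\lambda,\mu,\nu)>0$ and give a formula for it with exponentially small relative error. This range is optimal up to the absolute constant $c$. In particular, almost all Kronecker coefficients are positive, as Pak and Panova conjectured.

## 1. Introduction

For $\lambda\vdash n$, let $\chi^\lambda$ be the irreducible character of $S_n$, and put $f^\lambda=\chi^\lambda(1)$ and $\hat\chi^\lambda=\chi^\lambda/f^\lambda$. The Kronecker coefficients are
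$$g(\lambda,\mu,\nu)=\frac1{n!}\sum_{\sigma\in S_n}\chi^\lambda(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma).$$
We write $\operatorname{cyc}\sigma$ for the number of cycles of $\sigma$, $|\sigma|=n-\operatorname{cyc}\sigma$, and $(n)_d=n(n-1)\cdots(n-d+1)$. The sum of the contents of $\lambda$ is $\operatorname{ct}\lambda$. The letters $c,C$ denote positive absolute constants that may change from line to line. Standard facts about symmetric functions are in [Mac].

Let $A=A(n;\ell,m,r)$ be the largest $g(\lambda,\mu,\nu)$ over partitions of $n$ with at most $\ell$, $m$ and $r$ rows respectively. The coefficient is at most $1$ if $\ell=1$, and it vanishes if $\nu$ has more than $\ell m$ rows. So we may assume
$$2\le\ell\le m\le r\le \ell m. \tag{1}$$

### 1.1. Previous results

The main theorem of Pak and Panova [PP20] is
$$A\le E(n,D):=\Big(1+\frac Dn\Big)^n\Big(1+\frac nD\Big)^D,\qquad D=\ell mr. \tag{2}$$
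In [PP23] they proved $c_k\,n^{k^3-3k^2-3k+3}\le A(n;k,k,k)\le n^{k^3}$. Mishna and Trandafir [MT] gave explicit bounds that improve (2) in some cases with a bounded number of rows. For fixed $\ell,m,r$ the coefficients are piecewise quasi-polynomial, and their generic order of growth is understood [CDKW, BVW]. That theory does not give estimates uniform in $\ell,m,r$.

For individual coefficients, put
$$R=\frac{n!\,g(\lambda,\mu,\nu)}{f^\lambda f^\mu f^\nu}.$$
A recent preprint of Slonim [Sl] shows that $R\to1$ when all three dimensions are $\sqrt{n!}\,e^{-O(\sqrt n)}$. It also shows that $R\to e^{-1/24}$ for three staircases and $R\to e^{-1/3}$ for three squares. Teyssier [T] recently proved a uniform character bound that settles the Moore–Russell conjecture, improving on Féray and Śniady [FŚ]. Character bounds control $R$ from above. They do not give positivity when the character sum has substantial cancellation.

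### 1.2. New results

Below, $\prod_d$ and $\sum_d$ run over the three values $d=\ell,m,r$. Put
$$V=n\Big(1+\frac nD\Big),\qquad q=\ell+m+r-2,\qquad \delta=D-q-\sum_d\binom d2,$$
$$U=E(n,D)\,\Big(1+\frac nD\Big)^{-q}\,\prod_d\Big(\frac{d^2}{V}\Big)^{d(d-1)/4}.$$

**Theorem A.** *Assume (1).*

(i) *For all $n\ge1$,*
$$A\le E(n,D)\prod_d\min\Big\{1,\frac{2d^2}V\Big\}^{d(d-1)/4}\qquad\text{and}\qquad A\le\binom{n+\delta}{\delta}\le E(n,\delta).$$

(ii) *If $n\ge r^2$, then*
$$e^{-Cr^2}\,U\le A\le e^{5r^2}\,U.$$

(iii) *If $4\le n<r^2$, then $A=E(n,D_*)\,e^{O(n)}$, where $D_*=\prod_d\min\{d,\lfloor\sqrt n\rfloor\}$.*

When $n/r^2\to\infty$, the bound (2) is therefore too large by a factor $\exp\Theta\big(r^2\log(n/r^2)\big)$, and (ii) determines the logarithm of this factor asymptotically. For fixed lengths, (ii) gives $A\asymp n^\delta$. The exponent $\delta$ is the known generic degree of the Kronecker quasi-polynomial. The new content is the explicit upper bound and its sharpness uniformly in all parameters.

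The second theorem replaces the maximum by individual triples. Put $L(\lambda)=\max\{\lambda_1,\lambda_1'\}\ge\sqrt n$, and
$$\varepsilon=\frac{L(\lambda)L(\mu)L(\nu)}{n^2}\ge n^{-1/2},\qquad F=\hat\chi^\lambda\hat\chi^\mu\hat\chi^\nu .$$
Define
$$Z(t)=\sum_{\sigma\in S_n}t^{|\sigma|}F(\sigma),\qquad \log Z(t)=\sum_{j\ge1}b_jt^j.$$
Then $Z(1)=R$. Denoting a permutation by its nontrivial cycle lengths, we have
$$b_1=\frac{\operatorname{ct}\lambda\,\operatorname{ct}\mu\,\operatorname{ct}\nu}{\binom n2^2},\qquad b_2=\frac{(n)_3}3F(3)+\frac{(n)_4}8F(2,2)-\frac{b_1^2}2 .$$

**Theorem B.** *For all $\lambda,\mu,\nu\vdash n$ we have $R\le e^{Cn\varepsilon}$, and $|b_j|\le n(C\varepsilon)^j$ for $j\le n/4$. If $\varepsilon\le c$, then $g(\lambda,\mu,\nu)>0$ and*
$$g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\exp\Big(\sum_{j\le n/4}b_j+O(e^{-n/8})\Big).$$
*In particular, in this range $|\log R|\le Cn\varepsilon$ and $\log R=b_1+b_2+O(n\varepsilon^3)$.*

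The inequality $R\le e^{Cn\varepsilon}$ comes from a character bound of Moore–Russell type, for which we claim no priority over [T]. The new assertions are positivity, the matching lower bound and the expansion. Section 6 shows that $c$ cannot exceed $1$, and that $R$ can be exponentially small or exponentially large.

The main tool for Theorem B is a zero-free region for Schur functions.

**Theorem C.** *Regard $s_\lambda$ as a polynomial in the power sums $p_1,p_2,\dots$. It does not vanish at any complex point with $p_1=1$ and $|p_k|\le(c/L(\lambda))^{k-1}$ for all $k\ge2$.*

Cumulants of characters are used here as in Śniady [Śn]. Passing from a zero-free region to bounds on a logarithm is a classical idea; see [Ba], and [GGN] for a closely related setting. The lower bound in Theorem A refines the averaging idea of [PP23], and §2.2 uses the standard slice argument of invariant theory.

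## 2. Proof of Theorem A

### 2.1. An integral bound

Let $x,y,z$ be alphabets of sizes $\ell,m,r$, and put $t=n/(n+D)$. Then $t^{-n}(1-t)^{-D}=E(n,D)$. We use the identity
$$\prod_{i,j,k}(1-tx_iy_jz_k)^{-1}=\sum_{\lambda,\mu,\nu}t^{|\lambda|}g(\lambda,\mu,\nu)\,s_\lambda(x)s_\mu(y)s_\nu(z). \tag{3}$$

Let $\Delta$ denote the Vandermonde product. Consider two linear functionals on symmetric functions of $x$. The first takes the coefficient of $x^\lambda$. The second multiplies by $\Delta(x)$ and takes the coefficient of $\prod_i x_i^{\lambda_i+\ell-i}$. Both send $s_\lambda$ to $1$ and all Schur polynomials to nonnegative numbers.

Choose a subset $S$ of the three alphabets. Apply to (3) the second functional in the alphabets of $S$, and the first in the others. Integrating over the unit torus with Haar probability measure gives
$$A\le E(n,D)\int e^{-H}\prod_{w\in S}|\Delta(w)|,\qquad H=\sum_{i,j,k}\psi(x_iy_jz_k). \tag{4}$$
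Here, for $|u|=1$ and $v=t/(1-t)^2=V/D$,
$$\psi(u)=\log\frac{|1-tu|}{1-t}=\frac12\log\big(1+v|1-u|^2\big)=\sum_{p\ge1}\frac{t^p}p\big(1-\operatorname{Re}u^p\big)\ge0 .$$

Let $X_p=\frac1\ell\sum_ix_i^p$, and define $Y_p,Z_p$ likewise. Then
$$H=D\sum_p\frac{t^p}p\big(1-\operatorname{Re}X_pY_pZ_p\big).$$
These three averages lie in the unit disc, so by AM–GM,
$$|X_pY_pZ_p|\le|X_p|^{1/2}|Y_p|^{1/2}|Z_p|\le\tfrac14|X_p|^2+\tfrac14|Y_p|^2+\tfrac12|Z_p|^2 .$$
Also,
$$\sum_p\frac{t^p}p\big(1-|X_p|^2\big)=\frac1{\ell^2}\sum_{i<i'}\log\big(1+v|x_i-x_{i'}|^2\big).$$
Hence, for $\theta>0$,
$$e^{-\theta H}\le\prod_{w\in\{x,y,z\}}\ \prod_{i<i'}\big(1+v|w_i-w_{i'}|^2\big)^{-\beta_w/2},\qquad(\beta_x,\beta_y,\beta_z)=\theta D\Big(\frac1{2\ell^2},\frac1{2m^2},\frac1{r^2}\Big).$$

For $\beta\ge1$ and $\xi\ge0$, Bernoulli's inequality gives $\xi(1+v\xi^2)^{-\beta/2}\le(\beta v)^{-1/2}$. Write $d_w$ for the size of the alphabet $w$. If $\theta D\ge\max\{2m^2,r^2\}$, we obtain
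$$e^{-\theta H}\prod_{w\in S}|\Delta(w)|\le\prod_{w\in S}\Big(\frac{2d_w^2}{\theta V}\Big)^{d_w(d_w-1)/4}. \tag{5}$$
By (1), the value $\theta=1$ is allowed. Taking $S=\{w:2d_w^2<V\}$ in (4) proves the first bound in (i).

### 2.2. A slice bound

Let $B$ be a product of Borel subgroups of $GL_\ell$, $GL_m$ and $GL_r$. Call a nonzero tensor in $\mathbb C^\ell\otimes\mathbb C^m\otimes\mathbb C^r$ *rigid* if every element of $\operatorname{Lie}B$ that annihilates it is a triple of scalar matrices. The existence of a rigid tensor does not depend on the choice of $B$. We show that one exists under (1).

In format $2\times m\times m$, take as slices the identity matrix $I$ and the all-ones matrix $J$. Let the last two factors act by $M\mapsto YM+MZ$, with $Y$ upper triangular and $Z$ lower triangular. An annihilating triple satisfies
$$Y+Z\in\langle I\rangle,\qquad YJ+JZ\in\langle I,J\rangle.$$
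The first condition makes $Y$ diagonal and $Z=\gamma I-Y$. The second makes the matrix $(Y_{aa}-Y_{bb}+\gamma)_{a,b}$ symmetric. So $Y$ and $Z$ are scalar. Since $I$ and $J$ are independent, the remaining matrix is scalar too.

The slices of a rigid tensor in any direction are linearly independent, since a dependence would give an annihilating triangular matrix of rank one. Order them so that the Borel subgroup in that direction preserves the span of each initial segment, and append one more independent slice. An annihilator of the new tensor restricts to one of the old tensor, so it is scalar in the other two directions. By independence it is scalar in the extended direction as well. The new tensor is therefore rigid. In this way we enlarge the first dimension to $\ell\le m^2$, and then the third to $r\le\ell m$.

The $B$-orbit of a rigid tensor $T$ has dimension $\sum_d\binom{d+1}2-2=D-\delta$. Choose an affine subspace $W\ni T$ of dimension $\delta$ transverse to this orbit. Then $B\cdot W$ contains a neighbourhood of $T$.

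The coefficient $g(\lambda,\mu,\nu)$ is the dimension of a space of degree $n$ polynomials on which $B$ acts by a fixed character. Such a polynomial is determined by its restriction to $W$. Therefore
$$A\le\binom{n+\delta}\delta\le u^{-n}(1-u)^{-\delta}\qquad\text{for all }0<u<1. \tag{6}$$
Taking $u=n/(n+\delta)$ completes (i).

### 2.3. The upper bound in (ii)

**Case $D<6r^2$.** Take $u=t$ in (6) and use $(1+n/D)^{-2}\le D/V$. This gives
$$A\le E(n,D)\Big(1+\frac nD\Big)^{-q-\sum_d\binom d2}\le U\prod_d\Big(\frac D{d^2}\Big)^{d^2/4}\le Ue^{3D/4}\le e^{5r^2}U .$$

**Case $D\ge6r^2$.** Now (5) applies with $\theta=1/2$, and $2q/D\le1/2$. Taking all three alphabets in (4) gives
$$A\le E(n,D)\prod_d\Big(\frac{4d^2}V\Big)^{d(d-1)/4}\int e^{-2qH/D}.$$

For a cell $\omega$ of the $\ell\times m\times r$ array, let $H_\omega$ be the part of $H$ coming from the $q$ cells on the three axis-parallel lines through $\omega$. Then $\sum_\omega H_\omega=qH$. The $q$ monomials in $H_\omega$ can be ordered so that each contains a new variable. They are therefore independent and uniform on the unit circle. By convexity,
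$$\int e^{-2qH/D}\le\frac1D\sum_\omega\int e^{-2H_\omega}=\Big(\int_0^{2\pi}\frac{d\phi/2\pi}{1+v|1-e^{i\phi}|^2}\Big)^q=(1+4v)^{-q/2}=\Big(1+\frac{2n}D\Big)^{-q}.$$
Thus $A\le4^{3r^2/4}U\le e^{5r^2}U$.

### 2.4. The lower bound in (ii)

Let $N=\binom{n+D-1}n$. By (3),
$$P(\lambda,\mu,\nu)=g(\lambda,\mu,\nu)\,s_\lambda(1^\ell)s_\mu(1^m)s_\nu(1^r)/N$$
is a probability distribution on at most $(n+1)^{q-1}$ triples. Its entropy is at most $(q-1)\log(n+1)$, so
$$\log A\ge\mathbb E\log g\ge\log\frac N{(n+1)^{q-1}}-\mathbb E\log\big(s_\lambda(1^\ell)s_\mu(1^m)s_\nu(1^r)\big). \tag{7}$$
Stirling's formula gives $N\ge cE(n,D)/\sqrt V$. Both $\sqrt V$ and $n+1$ are at most $D(1+n/D)$, and $D^q\le r^{9r}$. Hence
$$\frac N{(n+1)^{q-1}}\ge e^{-Cr^2}E(n,D)\Big(1+\frac nD\Big)^{-q}. \tag{8}$$

Let $\alpha$ be one of the three random partitions and $d$ its row bound. Its law is that of the $GL_d$-isotypic decomposition of $\operatorname{Sym}^n(\mathbb C^d\otimes\mathbb C^{D/d})$, weighted by dimension. The sum of the $\binom n2$ transpositions of the $\mathbb C^d$ factors acts on the $\alpha$-component by $\operatorname{ct}\alpha$.

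By Schur's lemma, the partial trace onto two factors of the normalized projector on $\operatorname{Sym}^n\mathbb C^D$ is the normalized projector on $\operatorname{Sym}^2\mathbb C^D$. On the latter space, the swap of the $\mathbb C^d$ factors has normalized trace $(d+D/d)/(D+1)$. Therefore
$$2\,\mathbb E\operatorname{ct}\alpha=n(n-1)\frac{d+D/d}{D+1}\le n^2\Big(\frac dD+\frac1d\Big).$$

Put $l_i=\alpha_i+\frac{d+1}2-i$ for $1\le i\le d$. Then $\sum l_i=n$ and $\sum l_i^2=2\operatorname{ct}\alpha+dn+d(d^2-1)/12$. Since $d^2\le n\le V$,
$$\mathbb E\sum_{i<j}(l_i-l_j)^2=d\,\mathbb E\sum_i l_i^2-n^2\le d^2V+\frac{d^4}{12}\le8V\binom d2 .$$
Weyl's formula reads $s_\alpha(1^d)=\prod_{i<j}(l_i-l_j)\big/\prod_{i=1}^{d-1}i!$. The denominator is at least $(d/e^2)^{\binom d2}$, because $i!\ge d^ie^{-d}$. Concavity of the logarithm now gives
$$\mathbb E\log s_\alpha(1^d)\le\frac{d(d-1)}4\log\frac{8e^4V}{d^2}.$$
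Together with (7) and (8), this proves $A\ge e^{-Cr^2}U$.

### 2.5. Proof of (iii)

Put $d_*=\min\{d,\lfloor\sqrt n\rfloor\}$. The triple $(\ell_*,m_*,r_*)$ satisfies (1), and $D_*\ge r_*^2\ge n/4$. The corresponding value of $V$ satisfies $n\le V_*\le5n$. Since $(d_*^2/V_*)^{d_*^2/4}\ge e^{-V_*/4}$, part (ii) gives
$$A\ge A(n;\ell_*,m_*,r_*)\ge e^{-Cn}E(n,D_*).$$

For the upper bound we use the hook theorem of Berele and Regev [BR]. It says that the signed permutation representation of $S_n$ on $(\mathbb C^{k|k})^{\otimes n}$ contains every irreducible $\alpha$ with $\alpha_{k+1}\le k$. The character of this representation is at most $(2k)^{\operatorname{cyc}\sigma}$ in absolute value. A partition of $n$ with at most $d$ rows satisfies the hook condition for $k=d_*$. Counting invariants in the tensor product of the three such representations gives
$$A\le\frac1{n!}\sum_\sigma(8D_*)^{\operatorname{cyc}\sigma}\le8^n\binom{n+D_*-1}n\le8^nE(n,D_*).\qquad\blacksquare$$

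## 3. Cumulants of characters

Sections 3–5 are independent of Section 2, and we reuse some letters.

A *type* is a tuple $\mathbf k=(k_1,\dots,k_s)$ of integers $k_i\ge2$. We always write $d=\sum k_i$ and $j=d-s$. Then $s\le j$, $d\le2j$ and $\prod k_i\le2^j$. There are $2^{j-1}$ types with a given $j\ge1$.

Let $u$ be a symmetric function of types with $u(\varnothing)=1$. Its *cumulants* $\kappa_u$ are defined by
$$u(\mathbf k)=\sum_P\prod_{B\in P}\kappa_u(\mathbf k_B),$$
where $P$ runs over the set partitions of $\{1,\dots,s\}$ and $\mathbf k_B=(k_i)_{i\in B}$. The exponential formula says that
$$\log\sum_{\mathbf k}\frac{u(\mathbf k)}{s!}\prod_i\xi_{k_i}=\sum_{\mathbf k\ne\varnothing}\frac{\kappa_u(\mathbf k)}{s!}\prod_i\xi_{k_i}. \tag{9}$$
We also use the identity
$$\sum_P\prod_{B\in P}(|B|-1)!\,z^{|B|-1}=\sum_{\sigma\in S_s}z^{|\sigma|}=\prod_{i<s}(1+iz). \tag{10}$$

For $\lambda\vdash n$, put $\Sigma^\lambda(\mathbf k)=(n)_d\,\hat\chi^\lambda(\mathbf k)$ if $d\le n$, and $\Sigma^\lambda(\mathbf k)=0$ otherwise. Write $\kappa^\lambda$ for its cumulants. At $p_1=1$, Frobenius's formula becomes
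$$\tau_\lambda:=\frac{n!}{f^\lambda}s_\lambda=\sum_{\sigma\in S_n}\hat\chi^\lambda(\sigma)p_\sigma=\sum_{\mathbf k}\frac{\Sigma^\lambda(\mathbf k)}{s!}\prod_i\frac{p_{k_i}}{k_i}. \tag{11}$$

We use the Stanley–Féray formula [FŚ, Theorem 2]. If $\pi\in S_d$ has type $\mathbf k$, then
$$\Sigma^\lambda(\mathbf k)=\sum_{\substack{\alpha,\beta\in S_d\\ \alpha\beta=\pi}}\operatorname{sgn}(\alpha)\,N^\lambda(\alpha,\beta). \tag{12}$$
Here $N^\lambda(\alpha,\beta)$ counts the maps $\phi$ from $\{1,\dots,d\}$ to the boxes of $\lambda$ whose column is constant on each cycle of $\alpha$ and whose row is constant on each cycle of $\beta$.

The formula also holds for $d>n$. In that case every $\phi$ has $\phi(a)=\phi(b)$ for some $a\ne b$. Its contributions cancel under the involution $(\alpha,\beta)\mapsto(\alpha\,(a\,b),\,(a\,b)\,\beta)$.

The summand in (12) factors over the orbits of $\langle\alpha,\beta\rangle$, and these orbits are unions of cycles of $\pi$. So $\kappa^\lambda(\mathbf k)$ is the sum (12) restricted to *transitive* pairs.

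**Lemma 1.** *Let $W(\pi)=\sum L^{\operatorname{cyc}\alpha+\operatorname{cyc}\beta}$, summed over transitive pairs with $\alpha\beta=\pi$. If $1\le j\le L$, then $W(\pi)\le s!\,C^jL^{j+2}$.*

*Proof.* First let $\pi$ be one cycle, of length $d=j+1$. The central element $\sum_\sigma L^{\operatorname{cyc}\sigma}\sigma$ acts on an irreducible representation by the product of $L+\text{content}$ over its boxes. Only hooks have nonzero character at $\pi$. Put $Q(x)=x(x+1)\cdots(x+d-1)$. Fourier inversion gives
$$W(\pi)=\frac1{d!}\sum_{a=0}^{d-1}(-1)^a\binom{d-1}aQ(L-a)^2 .$$
By the mean value theorem for finite differences, the sum equals $(Q^2)^{(d-1)}(x)$ for some $x\in[L-j,L]$. This derivative is a sum of $(2d)!/(d+1)!$ products of $d+1$ factors, each lying in $[0,2L]$. Hence $W(\pi)\le4^{j+1}(2L)^{j+2}$.

Now let $s\ge2$. By transitivity, every cycle of $\pi$ contains a point $a$ such that $b=\beta(a)$ lies in another cycle. So each transitive pair has at least $s$ such choices of $(a,b)$.

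Fix $(a,b)$, and put $\pi'=\pi\,(a\,b)$ and $\beta'=\beta\,(a\,b)$. Then $\alpha\beta'=\pi'$, $\beta'(b)=b$ and $\alpha(b)=\pi(a)\ne b$. The points $a$ and $b$ lie in one cycle of $\pi'$, so $\langle\pi',\beta'\rangle$ is still transitive.

Delete $b$ from the cycle notation of $\alpha$, $\beta'$ and $\pi'$. The result is a transitive factorization $\bar\alpha\bar\beta=\bar\pi$ with $\operatorname{cyc}\bar\alpha=\operatorname{cyc}\alpha$ and $\operatorname{cyc}\bar\beta=\operatorname{cyc}\beta$. For fixed $(a,b)$ this map is injective. The permutation $\bar\pi$ depends only on $\pi,a,b$. It has $s-1$ cycles and the same value of $j$.

It follows that $sW(\pi)\le d^2\max W(\bar\pi)$. Iterating,
$$W(\pi)\le\frac{d^{2(s-1)}}{s!}\,4^{j+1}(2L)^{j+2}.$$
Since $d^{s-1}\le e^d(s-1)!$, the lemma follows. ∎

**Lemma 2.** *If $\mu\subseteq\lambda$, $L=L(\lambda)$ and $1\le j\le L$, then*
$$|\kappa^\lambda(\mathbf k)-\kappa^\mu(\mathbf k)|\le|\lambda/\mu|\;s!\,(CL)^j .$$

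*Proof.* A map counted by $N^\lambda$ but not by $N^\mu$ sends some point into $\lambda/\mu$. Choosing this point and its image fixes the column of one cycle of $\alpha$ and the row of one cycle of $\beta$. Every other cycle has at most $L$ choices. Thus
$$0\le N^\lambda(\alpha,\beta)-N^\mu(\alpha,\beta)\le d\,|\lambda/\mu|\,L^{\operatorname{cyc}\alpha+\operatorname{cyc}\beta-2}.$$
Sum over transitive pairs and apply Lemma 1. ∎

Lemma 2 reaches order $L$, which may be as small as $\sqrt n$. We need order about $n$. The next section shows that $L$ terms suffice to invert the Giambelli matrix, and this gives control at all orders.

## 4. Proof of Theorem C

Let $L=L(\lambda)$. Fix complex numbers $\theta_k$ with $|\theta_k|\le1$, and set
$$p_1=1,\qquad p_k=\theta_k(t/L)^{k-1}\quad(k\ge2).$$
Each $\tau_\mu$ becomes a polynomial in $t$ with $\tau_\mu(0)=1$. We must show that $\tau_\lambda(t)\ne0$ for $|t|\le c$. For a power series, write $\|\sum a_jt^j\|_\rho=\sum|a_j|\rho^j$. This norm is submultiplicative.

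Let $\lambda=(x_1,\dots,x_h\,|\,y_1,\dots,y_h)$ in Frobenius notation, so $h\le L$ and $0\le x_a,y_b<L$. Define an $h\times h$ matrix $G(t)$ by
$$G_{ab}(t)=x_a!\,y_b!\;s_{(x_a|y_b)}=\frac{\tau_{(x_a|y_b)}(t)}{x_a+y_b+1}.$$
Giambelli's formula gives $\det G(t)=\tau_\lambda(t)\det G(0)$, with $\det G(0)\ne0$.

Let $\mu^{ab}\subset\lambda$ be obtained by deleting the Frobenius coordinates $x_a$ and $y_b$. Then $|\lambda/\mu^{ab}|\le2L$. Applying Giambelli's formula to the minors of $G$ gives, as power series,
$$\big(G(t)^{-1}\big)_{ba}=\big(G(0)^{-1}\big)_{ba}\;\frac{\tau_{\mu^{ab}}(t)}{\tau_\lambda(t)}. \tag{13}$$

**The first factor in (13).** By the Cauchy determinant,
$$\big|\big(G(0)^{-1}\big)_{ba}\big|=(x_a+y_b+1)\prod_{i\ne a}\frac{x_i+y_b+1}{|x_a-x_i|}\prod_{i\ne b}\frac{x_a+y_i+1}{|y_b-y_i|}.$$
The $x_i$ are strictly decreasing integers, so the first product is at most
$$\frac{(2L)^{a-1}}{(a-1)!}\cdot\frac{(2L)^{h-a}}{(h-a)!}\le e^{4L}.$$
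The same bound holds for the second product. So the entry is at most $2Le^{8L}\le e^{9L}$.

**The second factor in (13).** Write $\log(\tau_{\mu^{ab}}/\tau_\lambda)=\sum_j\gamma_jt^j$. By (9), (11) and Lemma 2, there is an absolute constant $C_1\ge1$ such that $|\gamma_j|\le2L\,C_1^j$ for $j\le L$. Put $\rho=1/(2C_1)$. Then $\|\sum_{j\le L}\gamma_jt^j\|_\rho\le2L$. So the Taylor polynomial of degree $L$ of $\tau_{\mu^{ab}}/\tau_\lambda$ has norm at most $e^{2L}$.

**An approximate inverse.** Let $K(t)$ be the Taylor polynomial of degree $L$ of $G(t)^{-1}$. We have shown that $\|K_{ba}\|_\rho\le e^{11L}$. From (10), (11) and $|\hat\chi|\le1$ we get
$$\|G_{ab}\|_\rho\le\prod_{i<2L}\Big(1+\frac{i\rho}L\Big)\le e^{2L}.$$
Hence the entries of $GK-I$ have norm at most $Le^{13L}$, and they contain only powers $t^j$ with $j>L$.

For $|t|\le e^{-15}\rho$, every absolute row sum of $G(t)K(t)-I$ is therefore at most $L^2e^{13L}e^{-15L}<1$. So $G(t)$ is invertible, and $\tau_\lambda(t)\ne0$. ∎

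**Corollary 3.** *For every $\lambda\vdash n$ and every nonempty type,*
$$|\kappa^\lambda(\mathbf k)|\le n\,(s-1)!\,\big(CL(\lambda)\big)^j .$$

*Proof.* The polynomial $\tau_\lambda(t)$ has degree less than $n$, and its zeros $t_i$ satisfy $|t_i|>c$. Hence
$$\big|[t^j]\log\tau_\lambda\big|=\frac1j\Big|\sum_it_i^{-j}\Big|\le\frac n{jc^j}.$$
This coefficient is a polynomial in the $\theta_k$, and the bound holds on the whole unit polydisc. By Cauchy's inequality, each coefficient of this polynomial obeys the same bound.

By (9) and (11), the coefficient of $\prod_i\theta_{k_i}$ is $L^{-j}\kappa^\lambda(\mathbf k)\big/\big(\prod_ik_i\prod_km_k!\big)$, where $m_k$ is the multiplicity of $k$ in $\mathbf k$. The denominator is at most $2^js!$, and $s\le j$. ∎

## 5. Proof of Theorem B

Say that a function $u$ of types *has scale $y$* if
$$|\kappa_u(\mathbf k)|\le y^j(s-1)!\,n^{1-s}.$$
By Corollary 3, the function $u_\lambda(\mathbf k)=\Sigma^\lambda(\mathbf k)/n^d$ has scale $CL(\lambda)/n$. For $d\le n$, put $w(\mathbf k)=n^d/(n)_d$, so that $\hat\chi^\lambda=u_\lambda w$.

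**Step 1: the upper bound.** We have $w\le e^d$. Applying (10) with $z=1/n$ gives $|u_\lambda(\mathbf k)|\le2^s(CL(\lambda)/n)^j$. Therefore
$$|\hat\chi^\lambda(\sigma)|\le\big(CL(\lambda)/n\big)^{|\sigma|}\qquad(\sigma\in S_n). \tag{14}$$
Using (10) again, with the norm at radius $\rho=e$,
$$R\le\|Z\|_e\le\sum_\sigma(C\varepsilon/n)^{|\sigma|}\le e^{Cn\varepsilon}. \tag{15}$$

**Step 2: $w$ has scale $C$ on types with $d\le n/2$.** Split $\{1,\dots,d\}$ into intervals of lengths $k_1,\dots,k_s$. A *configuration* assigns to each $a$ a finite word in the letters $1,\dots,a-1$. Its weight is $n^{-(\text{total length})}$. The total weight of all configurations is
$$\prod_{a=1}^d\Big(1-\frac{a-1}n\Big)^{-1}=w(\mathbf k).$$

Joining each $a$ to the letters of its word defines a graph on the $s$ intervals. Configurations factor over its connected components. So $\kappa_w(\mathbf k)$ is the total weight of the connected configurations, and these have total length at least $s-1$. With $z=n/(2d)\ge1$,
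$$0\le\kappa_w(\mathbf k)\le z^{1-s}\prod_{a=1}^d\Big(1-\frac{z(a-1)}n\Big)^{-1}\le\Big(\frac{2d}n\Big)^{s-1}2^d\le(2e^2)^d(s-1)!\,n^{1-s}.$$

**Step 3: the coefficients $b_j$.** Let $j\le M:=\lfloor n/4\rfloor$, so that $d\le n/2$. Let $u_1,\dots,u_5$ be the functions $u_\lambda,u_\mu,u_\nu,w,w$, and let $u$ be their product. The product of their scales is $C\varepsilon/n$.

Expand each $u_a$ in cumulants and group the terms by the join of the five set partitions. This gives
$$\kappa_u(\mathbf k)=\sum_{P_1\vee\dots\vee P_5=\hat1}\ \prod_{a=1}^5\prod_{B\in P_a}\kappa_{u_a}(\mathbf k_B),$$
where $\hat1$ is the partition with one block. In each term, $\eta:=\sum_a(s-|P_a|)\ge s-1$. Since $s\le n$, we have $n^{-\eta}\le(s/n)^{s-1}s^{-\eta}$. Now drop the condition on the join and apply (10) with $z=1/s$:
$$|\kappa_u(\mathbf k)|\le(C\varepsilon/n)^j(s/n)^{s-1}2^{5s}\le(C\varepsilon/n)^j(32e)^s\,s!\,n^{1-s}.$$

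As in (11),
$$Z(t)=\sum_{\mathbf k:\ d\le n}\frac{(n)_dF(\mathbf k)}{s!}\prod_i\frac{t^{k_i-1}}{k_i},\qquad(n)_dF(\mathbf k)=n^du(\mathbf k).$$
Apply (9) with $\xi_k=n^kt^{k-1}/k$, modulo $t^{M+1}$. We obtain
$$|b_j|\le\sum_{\mathbf k:\ d-s=j}\frac{n^{j+s}}{s!}\,|\kappa_u(\mathbf k)|\le n(C\varepsilon)^j\qquad(j\le M).$$

**Step 4: summation.** Let $\varepsilon\le c$ with $c$ small, and put $\Phi(t)=\sum_{j\le M}b_jt^j$. By Step 3 and (15), there is an absolute constant $C_2$ with $\|\Phi\|_e\le C_2n\varepsilon$ and $\|Z\|_e\le e^{C_2n\varepsilon}$. The series $Z-e^\Phi$ contains only powers $t^j$ with $j>n/4$. Hence
$$|R-e^{\Phi(1)}|\le e^{-n/4}\|Z-e^\Phi\|_e\le2e^{C_2n\varepsilon-n/4}.$$
The number $\Phi(1)$ is real and at least $-C_2n\varepsilon$. If also $c\le1/(16C_2)$, it follows that
$$|Re^{-\Phi(1)}-1|\le2e^{-n/8}.$$

Finally, $n\ge\varepsilon^{-2}\ge c^{-2}$, so the right side is less than $1/2$ for small $c$. Thus $R>0$ and $\log R=\Phi(1)+O(e^{-n/8})$. The last two assertions of the theorem follow from Step 3 and $n\varepsilon^3\ge n^{-1/2}$. ∎

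## 6. Consequences and optimality

**Almost all Kronecker coefficients are positive.** By Erdős and Lehner [EL], all but a fraction $o(1)$ of the partitions of $n$ have $L(\lambda)=O(\sqrt n\log n)$. For triples of such partitions, $n\varepsilon^3\to0$. Therefore a fraction $1-o(1)$ of all triples satisfy
$$g(\lambda,\mu,\nu)=(1+o(1))\,e^{b_1+b_2}\,\frac{f^\lambda f^\mu f^\nu}{n!}>0 .$$
This proves the positivity conjecture in [PP20, §10.6].

**A lower bound for individual triples with few rows.** Fix $K\ge1$ and let $k^2\le n\le ck^3/K^3$. Suppose that $\lambda,\mu,\nu$ have at most $k$ rows, each of length at most $Kn/k$. Then $\varepsilon\le c$. All hook lengths are at most $2Kn/k$, so each of the three dimensions lies between $(k/(2eK))^n$ and $k^n$. Theorem B gives
$$g(\lambda,\mu,\nu)=(k^3/n)^n\,e^{O_K(n)}$$
for every such triple. This matches (2) up to a factor $e^{O_K(n)}$.

**Rectangles, and optimality of the range.** Let $\lambda=(a^k)$ with $a\ge k$, so $n=ak$. For both triples $(\lambda,\lambda,\lambda)$ and $(\lambda,\lambda,\lambda')$ we have $\varepsilon=a/k^2$. Also $\operatorname{ct}\lambda=-\operatorname{ct}\lambda'=n(a-k)/2$. For $a\le ck^2$, Theorem B gives
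$$\log R=\pm\frac{(a-k)^3}{2n}+O(n\varepsilon^2),$$
with the plus sign for the first triple and the minus sign for the second.

So the estimate $|\log R|\le Cn\varepsilon$ has the right order in both directions. When $\varepsilon$ is a small constant, the second triple has $R=e^{-\Theta(n)}$, although the identity permutation alone contributes $1$ to $R$.

If $a=k^2+1$, then $\lambda'$ has more than $k^2$ rows, so $g(\lambda,\lambda,\lambda')=0$. Here $\varepsilon=1+k^{-2}$. Thus Theorem B fails for every $c>1$.

**Staircases and squares.** Suppose that $\lambda$ and $\mu$ are self-conjugate and $\varepsilon\le c$. Their characters vanish on transpositions, so $b_1=0$. Corollary 3 and (14) give $n^4F(2,2)=O(\varepsilon^2)$. Hence
$$\log R=\tfrac13(n)_3F(3)+O(n\varepsilon^3).$$
The classical formula $\frac13(n)_3\,\hat\chi^\lambda(3)=\sum_{(i,j)\in\lambda}(j-i)^2-\binom n2$ gives $\hat\chi^\lambda(3)\sim-1/(2n)$ for the staircase and $\hat\chi^\lambda(3)\sim-1/n$ for the square. The constants $e^{-1/24}$ and $e^{-1/3}$ of [Sl] follow as special cases.
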